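\documentclass{article}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{algorithm,algorithmic}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newcommand{\MSF}{\mathrm{MSF}}
\newcommand{\Pop}{\mathrm{Pop}}
\newcommand{\Stay}{\mathrm{Stay}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\suc}{\mathrm{succ}}

\title{Minimum Spanning Trees\\ (below the Inverse Ackermann Bound)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
How closely can a deterministic comparison algorithm approach the information-theoretic bound? For sorting under partial information, the answer is: within a constant factor. For the minimum spanning tree of a graph with $n$ vertices and $m$ edges, the information-theoretic bound is at most $m$. Yet the best deterministic algorithm we are aware of, due to Chazelle ({\em J.\ ACM 47 (6), 1028--1047, 2000}), has complexity $O(m\,\alpha(m,n))$, where $\alpha$ is the inverse Ackermann function.

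We show that this bound is not optimal. Minimum spanning trees can be computed deterministically, on a pointer machine, in time
\begin{enumerate}
\item $O(m+n\,\alpha(n))$;
\item $O(m+n\,\alpha(\alpha(\cdots\alpha(n)\cdots)))$, for any fixed number of compositions;
\item $O(m+n\,\varphi_k(n))$ for any fixed $k$, where $\varphi_2\leq\alpha$ and each $\varphi_{k+1}$ grows more slowly than every fixed iterate of $\varphi_k$.
\end{enumerate}
We bound the number of comparisons, and the running times follow from a theorem of Pettie and Ramachandran. The proof uses no soft heaps. Its main step shows that a long sequence of reductions, each costing a constant number of comparisons per edge, can be replaced by a single such reduction. Whether $O(m)$ comparisons suffice remains open.
\end{abstract}

\section{Introduction}

\paragraph*{Problem Definition}

This paper is about the following problem.\medskip

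{\it The edges of a known graph $G$, with $n$ vertices and $m$ edges, carry unknown distinct weights. Find the minimum spanning forest of $G$ by asking questions of the form ``is edge $x$ lighter than edge $y$?''.}\medskip

Like sorting under partial information, this is a problem about a hidden linear order and a poset. Each maximal spanning forest $T$ defines a poset on the edges, in which an edge outside $T$ lies above the edges of its fundamental cycle. The hidden order extends exactly one of these posets. In sorting under partial information, the poset is given and the linear extension is sought. Here it is the poset that is sought. There are at most $2^m$ candidates, so the information-theoretic bound is at most $m$. Conversely, every edge on a cycle (other than a loop) must take part in some comparison, so $\Omega(m)$ comparisons are needed in general.

\paragraph*{Previous Results}

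Fredman~\cite{F76} asked how good the information-theoretic bound is for problems of this kind. For sorting under partial information, Kahn and Saks~\cite{KS84} proved that it is tight up to a constant factor, and Kahn and Kim~\cite{KK95} attained it in polynomial time. Cardinal, Fiorini, Joret, Jungers and Munro~\cite{CFJJM} removed the ellipsoid algorithm, and confined all expensive work to a preprocessing phase whose result can be reused. Later papers optimized the running time~\cite{HR24,HHIRTT,R26}.

For spanning trees, Fredman's question has resisted. Bor\r{u}vka's algorithm performs $O(m\log n)$ comparisons. Fredman and Tarjan~\cite{FT87} obtained $O(m+n\log n)$ and $O(m\log^* n)$, and Gabow, Galil, Spencer and Tarjan~\cite{GGST86} obtained $O(m\log\log^* n)$. Chazelle~\cite{C00} and Pettie~\cite{P99} reached $O(m\,\alpha(m,n))$ by means of the soft heap. Linear bounds are known for verifying a given tree, by Koml\'os~\cite{K85}, and for randomized algorithms, by Karger, Klein and Tarjan~\cite{KKT95}.

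Pettie and Ramachandran~\cite{PR02} showed that the deterministic time complexity of the problem equals its decision-tree complexity, up to a constant factor. Thus counting comparisons is all that matters. To our knowledge, no upper bound on this count better than Chazelle's has been found.

\paragraph*{Contribution}

In Section~\ref{sec:prelim} we define slowly growing functions $\varphi_1,\varphi_2,\ldots$. They satisfy $\varphi_2\leq\alpha$, and $\varphi_3=O(\alpha^{(j)})$ for every fixed $j$, where $\alpha^{(j)}$ is the $j$-fold composition of $\alpha$ with itself.

\begin{theorem}
\label{th:main}
For every fixed $k\geq 1$, the minimum spanning forest of a graph with $n$ vertices and $m$ edges can be computed deterministically, on a pointer machine, in time $O(m+n\,\varphi_k(n))$. In particular, it can be computed in time $O(m+n\,\alpha^{(j)}(n))$ for every fixed $j$.
\end{theorem}

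Table~\ref{tab:results} places this among the earlier bounds.

\begin{table}[h!]
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Reference & Deterministic time & Case $m=O(n)$\\
\hline\hline
\cite{GGST86} & $O(m\log\log^* n)$ & $O(n\log\log^* n)$\\
\hline
\cite{C00,P99} & $O(m\,\alpha(m,n))$ & $O(n\,\alpha(n))$\\
\hline\hline
{\bf Theorem~\ref{th:main}}, $k=3$ & $O(m+n\,\alpha^{(j)}(n))$ & $O(n\,\alpha^{(j)}(n))$\\
\hline
{\bf Theorem~\ref{th:main}} & $O(m+n\,\varphi_k(n))$ & $O(n\,\varphi_k(n))$\\
\hline
\end{tabular}
\end{center}
\caption{\label{tab:results}Bounds for connected graphs. The hidden constants may depend on $j$ and $k$.}
\end{table}

Three comments are in order.
\begin{itemize}
\item The theorem rules out the possibility that spanning trees, like the union--find problem, have inverse Ackermann complexity.
\item The bound $O(m\,\alpha(m,n))$ is linear only if $m/n$ is at least the inverse of some fixed row of Ackermann's function. Ours is linear as soon as $m/n\geq\alpha^{(j)}(n)$.
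\item The algorithm of~\cite{PR02} does not depend on $k$, and meets all these bounds at once. We do not prove that it runs in linear time, because our constants grow with $k$.
\end{itemize}

\paragraph*{Outline and Key Ideas}

It is enough to discard a constant fraction of the edges. Suppose that an endpoint of an edge $x$ is known to be joined to a vertex $p$ by edges lighter than $x$. Then that endpoint may be moved to $p$. Such moves transform the graph into graphs that are denser, or have smaller components, and are therefore easier. We call a rule for moving edges a {\sl routing} (Section~\ref{sec:routing}). In Section~\ref{sec:cut} we compute a routing that separates two scales, with $O(1)$ comparisons per edge.

Applying $D$ such reductions in a row costs $D$ comparisons per edge. We would like to compute the routing on a small part of the edges and then reuse it, in the way the preprocessing of~\cite{CFJJM} is reused. Checking that a fresh edge may follow a known routing costs $O(1)$ comparisons, however many reductions were composed to obtain it. The difficulty is that, against a deterministic algorithm, an adversary can make the fresh edges lighter than the ones already used, so that the check fails.

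The first key idea is that such failures are profitable. Fresh light edges close cycles on which the edges used earlier are heaviest, and those edges can be discarded. We therefore split the edges into parts and process one part per round. Every edge keeps a stack of routings. In each round, the edges of the current part are checked against the top of their stacks. Successes are used to compute one more reduction, which is pushed. Failures cause pops. A stack never has height more than $D$, so if there are many more than $D$ rounds, almost every push is undone, and then it has been paid for.

The second key idea is information-theoretic. The argument needs each part to be representative of all the edges, although the adversary sees the partition. By a counting lemma of Fredman, the stacks can evolve in only about $2^{n}$ ways, up to lower-order factors in the exponent. Hence a single partition is representative for all evolutions simultaneously.

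The outcome (Section~\ref{sec:iterate}) is again a reduction with constant cost per edge, so the construction can be applied to its own output. Section~\ref{sec:final} derives Theorem~\ref{th:main}. An appendix verifies the growth rates.

\paragraph*{Other Related Works}

Several ingredients have known ancestors. Discarding the edges that are heavy with respect to the forest of a sample is the method of~\cite{KKT95}. The reduction of Section~\ref{sec:cut} plays the role of the partition procedure of~\cite{PR02}, and its first iteration plays the role of Chazelle's hierarchy~\cite{C00}. Cutting a tree at rapidly growing scales is standard for path queries~\cite{AS87}. We use nets in the sense of Haussler and Welzl~\cite{HW87}, and the ``Occam's razor'' argument of Blumer et al.~\cite{BEHW87}. Kane, Lovett and Moran~\cite{KLM19} derandomized decision trees for other problems through uniform convergence. The stack argument of Section~\ref{sec:iterate} is, as far as we know, new.

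\section{Preliminaries}
\label{sec:prelim}

Logarithms are binary, except for $\ln$. We write $g^{(j)}$ for the $j$-fold composition of a function $g$.

\paragraph*{Complexity Measures}

From now on only comparisons are counted. All other computation is free, including exhaustive searches over all linear orders of the edges. This is justified by the following result.

\begin{theorem}[\cite{PR02}]
\label{th:PR}
Let $\mathcal T(m,n)$ be the maximum, over all graphs with $n$ vertices and $m$ edges, of the depth of an optimal comparison tree for the minimum spanning forest. There is a deterministic pointer-machine algorithm for the problem with running time $O(\mathcal T(m,n)+m+n)$.
\end{theorem}

\paragraph*{Forests and Paths}

Graphs may have loops and parallel edges. We write $x<y$ when edge $x$ is lighter than edge $y$, and $\MSF(L)$ for the minimum spanning forest of a set $L$ of edges. An edge $x$ is {\sl $L$-heavy} if its ends are joined by a path in $L$ whose edges are all lighter than $x$. The empty path is allowed, so loops are always heavy. A heavy edge is not in the minimum spanning forest of the graph.

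We use the {\sl minimax property} throughout: if two nodes are joined in $L$ by a path with all edges at most $y$, then the same is true in $\MSF(L)$. We also use linear-time selection~\cite{BFPRT}, the $O(m+n\log n)$ algorithm of~\cite{FT87}, and the following theorem.

\begin{theorem}[\cite{K85}]
\label{th:komlos}
Given a forest on $N$ nodes and $q$ paths in it, the heaviest edge of every one of these paths can be found with $O(N+q)$ comparisons in total.
\end{theorem}

\paragraph*{Counting and Sampling}

The next lemma is due to Fredman, see~\cite{GYY80}.

\begin{lemma}
\label{lem:count}
Let $S_1,\ldots,S_q$ be nonempty subsets of a set of size $y$. As the linear order on this set varies, the tuple $(\max S_1,\ldots,\max S_q)$ takes at most $\binom{q+y}{y}$ values.
\end{lemma}

\begin{proof}
It suffices to show that the tuple is determined by the number of times each element occurs in it. Suppose that two orders give tuples $(a_j)$ and $(b_j)$ with the same multiplicities. Let $w$ be an injective weight function inducing the first order. Then $\sum_j w(a_j)=\sum_j w(b_j)$, and $w(a_j)\geq w(b_j)$ for all $j$. Hence $a_j=b_j$ for all $j$.
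\end{proof}

\begin{lemma}
\label{lem:sample}
Let $\mathcal X$ be a nonempty family of subsets of a finite set $B$, and let $0<\varepsilon<1$.
\begin{enumerate}[(i)]
\item There is a set $Q\subseteq B$ of size at most $1+\varepsilon^{-1}\ln|\mathcal X|$ that meets every $X\in\mathcal X$ with $|X|>\varepsilon|B|$. We call $Q$ an {\em $\varepsilon$-net} of $B$ for $\mathcal X$.
\item For every $J\geq1$, the set $B$ can be partitioned into possibly empty parts $B_1,\ldots,B_J$ such that, with $\tau:=1+\ln(J|\mathcal X|)$,
$$|X\cap B_j|\leq(1+\varepsilon)\Big(\frac{|X|}{J}+\frac{\tau}{\varepsilon}\Big)\qquad\text{for all $X\in\mathcal X$ and all $j$.}$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Draw $1+\lfloor\varepsilon^{-1}\ln|\mathcal X|\rfloor$ elements of $B$ independently and uniformly. A fixed $X$ with $|X|>\varepsilon|B|$ is missed with probability less than $1/|\mathcal X|$.

(ii) Put each element in a uniformly random part. Let $Y:=|X\cap B_j|$ and $\mu:=|X|/J$. Then $\mathbb E[(1+\varepsilon)^Y]\leq e^{\varepsilon\mu}$. Since $\ln(1+\varepsilon)\geq\varepsilon/(1+\varepsilon)$, Markov's inequality shows that $Y$ exceeds the stated bound with probability at most $e^{-\tau}$. A union bound concludes.
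\end{proof}

Finding these objects requires no comparisons. When the members of $\mathcal X$ are not subsets of $B$, we apply the lemma to their intersections with $B$.

\paragraph*{Fast-Growing Functions}

Let $\mathcal M$ be the set of nondecreasing functions $h$ on the positive integers such that $h(i)>i$ for all $i$. Define operators $\Phi_0,\Phi_1,\ldots$ by
$$
\Phi_0(h):=h\circ h,\qquad\qquad \Phi_{k+1}(h)(i):=\big(\Phi_k^{\,i}(h)\big)(i),
$$
where $\Phi_k^{\,i}$ means that $\Phi_k$ is applied $i$ times. With $\suc(i):=i+1$, let
$$
f_k:=\Phi_k(\suc),\qquad\qquad \varphi_k(n):=\min\{i: f_k(i)\geq n\}.
$$
For Ackermann's function we take $A_0:=\suc$ and $A_{r+1}(i):=A_r^{(i)}(i)$, and we let $\alpha(n):=\min\{i:A_i(i)\geq n\}$. The other usual definitions change $\alpha$ by at most an additive constant. The following facts are proved in Appendix~\ref{app:growth}.

\begin{lemma}
\label{lem:growth}
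Each $\Phi_k$ maps $\mathcal M$ to $\mathcal M$. Moreover:
\begin{enumerate}[(i)]
\item $f_k(i)\geq 2^i$ and $f_{k+1}(i)\geq f_k^{(2^{i-1})}(i)$ for all $k,i\geq1$;
\item $\varphi_2\leq\alpha$, and $\varphi_{k+1}(n)\leq\max\{j,\varphi_k^{(j)}(n)\}$ for all $j,k\geq 1$.
\end{enumerate}
\end{lemma}

\section{Routings}
\label{sec:routing}

Fix a set $E$ of at most $m$ weighted edges. Every graph below has a subset of $E$ as its edge set, with the same weights, but the ends of an edge may differ from one graph to another.

A {\sl routing} $\psi$ of a graph $H$ consists of:
\begin{itemize}
\item a finite set of new nodes, each having a {\sl label}, which is a node of $H$, and a {\sl level}, which is a positive integer;
\item for some of the edges $x=uv$ of $H$, an {\sl image} $u'v'$, where $u'$ and $v'$ are new nodes of the same level, associated with $u$ and $v$ respectively.
\end{itemize}
The new nodes and the images form the {\sl image graph} of $\psi$.

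Let $F$ be a set of edges of $H$. An edge $x=uv$ with image $u'v'$ is {\sl valid} for $(F,\psi)$ if $F$ contains a path from $u$ to the label of $u'$ and a path from $v$ to the label of $v'$, both made of edges lighter than $x$. An edge is {\sl settled} by $(F,\psi)$ if it is valid for $(F,\psi)$ or $F$-heavy.

\begin{lemma}
\label{lem:lift}
Let $L$ be a set of edges that are valid for $(F,\psi)$. Suppose that two new nodes are joined by a path of images of edges of $L$, all lighter than $x$. Then their labels are joined in $H$ by a path of edges of $F\cup L$, all lighter than $x$.
\end{lemma}

\begin{proof}
If $y\in L$, then the labels of the ends of its image are joined by a walk consisting of $y$ and of edges of $F$ lighter than $y$. Concatenate these walks.
\end{proof}

We measure sizes on the scale $s_i:=2^{2^i}$. A function is {\sl tame} if it has the form $t(i)=2^{c\,i^c}$ for a constant $c\geq1$. Sums and products of tame functions are bounded by tame functions, and so is $t(i)^{O(i)}$. The function $\log s_i$ is tame, and $t(i)/s_i\to0$ for every tame $t$.

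The following proposition is the heart of the paper. It reduces graphs whose component sizes are governed by $\Phi_k(h)$ to graphs whose component sizes are governed by $h$. The procedure may call a {\sl subroutine} that returns the minimum spanning forest of a graph. These calls are accounted for separately.

\begin{proposition}
\label{prop:main}
For every $k\geq0$ there are constants $c_k$ and $0<\gamma_k\leq1$, and a tame function $t_k$, with the following property. Let $h\in\mathcal M$, $i\geq1$ and $\lambda\geq1$. Let $H$ be a graph with at most $N:=\lambda m/s_i$ nodes, whose components have at most $s_{\Phi_k(h)(i)}$ nodes each. Then there are a set $\mathcal R$ of at most $2^{t_k(i)N}$ routings of $H$, and a procedure that, given any set $A$ of edges of $H$, returns a forest $F\subseteq A$ and a routing $\psi\in\mathcal R$, such that:
\begin{enumerate}[(a)]
\item Every routing in $\mathcal R$ has all its levels at least $i$, and has at most $t_k(\ell)\,\lambda m/s_\ell$ nodes of level $\ell$. In its image graph, every component of level $\ell$ has at most $s_{h(\ell)}$ nodes, and is no larger than the largest component of $H$.
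\item At least $\gamma_k|A|-t_k(i)N$ edges of $A$ are settled by $(F,\psi)$.
\item The procedure performs at most $c_k|A|+t_k(i)N$ comparisons, besides calls to the subroutine. These calls involve at most $t_k(i)N$ edges in total, and no component larger than the largest component of $H$.
\end{enumerate}
\end{proposition}

It is essential that $\mathcal R$ depends neither on $A$ nor on the weights, and that a routing may give images to edges outside $A$.

In the proof we may assume $N\geq1$, since otherwise $H$ is empty. We call a quantity {\sl small} if it is at most $t(i)N$ for a tame function $t$ depending only on $k$. We need two observations.

First, for every tame $t$,
\begin{equation}
\label{eq:sum}
\sum_{\ell\geq i}t(\ell)\,\frac{\lambda m}{s_\ell}\quad\text{is small.}
\end{equation}
Indeed, $s_\ell\geq s_i\sqrt{s_\ell}$ for $\ell>i$, and $\sum_\ell t(\ell)/\sqrt{s_\ell}$ converges.

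Second, let $q\leq2m$ and let $y\leq t(i)N$ be a positive integer. The function $(e(q+y)/y)^y$ bounds $\binom{q+y}{y}$ and increases with $y$. Since $m/N\leq s_i$, we get
\begin{equation}
\label{eq:binom}
\log\binom{q+y}{y}\leq t(i)\,N\log\big(e(1+2s_i)\big),\quad\text{which is small.}
\end{equation}
In particular, the logarithm of the number of forests in $H$ is small, because each of them is a set of at most $N$ edges.

\section{Separating Two Scales}
\label{sec:cut}

In this section we prove Proposition~\ref{prop:main} for $k=0$. The components of $H$ have at most $s_{h(h(i))}$ nodes. Let $z:=s_{h(i)}$. Loops are always settled, so we may assume that $A$ has none.

Every forest $F$ on the nodes of $H$ has a set $Z=Z(F)$ of at most $N/z$ nodes such that the components of $F-Z$ have fewer than $z$ nodes. To find one, root the trees. Then repeatedly put in $Z$ a deepest node whose remaining subtree has at least $z$ nodes, and delete this subtree. We fix one such set for each $F$.

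\begin{algorithm}[h!]
\caption{The procedure for $k=0$}\label{alg:cut}
\begin{algorithmic}[1]
\STATE \label{line:groups} at each node $u$, split the $d(u)$ incident edges of $A$ into at most $16$ groups that are consecutive in weight and have size at most $\lceil d(u)/16\rceil$; let $g(u,x)$ be the heaviest edge in the group of $x$ at $u$
\STATE let $Q$ be a $\frac18$-net of $A$ for the family $\mathcal X$ defined below
\STATE let $F:=\MSF(Q)$ and $Z:=Z(F)$
\STATE \label{line:anchor} in each tree of $F$ meeting $Z$, identify the nodes of $Z$ and compute a minimum spanning tree; for each node $u$ of the tree, let $\pi(u)\in Z$ be the node at which the resulting path from $u$ reaches $Z$
\RETURN $F$ and the routing $\psi$ defined below
\end{algorithmic}
\end{algorithm}

Given a forest $T$ of $H$ and a linear order on $E$, say that $x=uv\in A$ is {\sl late} unless $T$ contains a path from $u$ to $v$ whose edges are all at most $g(u,x)$ and at most $g(v,x)$. Let $\mathcal X$ be the family of the sets of late edges, over all $T$ and all linear orders, with the edges $g(u,x)$ kept fixed. For a given $T$, the set of late edges is determined by the maxima of at most $2m$ sets, each being a path of $T$ together with one edge $g(u,x)$. These are subsets of a set of at most $17N$ edges. By Lemma~\ref{lem:count} and~\eqref{eq:binom}, $\log|\mathcal X|$ is small, and so is $|Q|$.

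The routing $\psi$ has the nodes of $H$ as its new nodes, each labeled by itself. The nodes outside $Z$ have level $i$, and the nodes of $Z$ have level $h(i)$. An edge $uv$ of $H$ whose ends lie in the same component of $F-Z$ is its own image. Any other edge $uv$ gets the image $\pi(u)\pi(v)$, provided both nodes are defined.

Let $\mathcal R$ consist of all routings that can arise in this way. Such a routing is determined by $F$ and by the subset of $F$ computed in line~\ref{line:anchor}, so $\log|\mathcal R|$ is small.

There are at most $N$ nodes of level $i$, and their components have fewer than $s_{h(i)}$ nodes. There are at most $N/z\leq\lambda m/s_{h(i)}$ nodes of level $h(i)$. Every component of the image graph is contained in a component of $H$, so it has at most $s_{h(h(i))}$ nodes. This proves (a).

Line~\ref{line:groups} takes $O(|A|)$ comparisons, by selection. The remaining work consists of subroutine calls on at most $|Q|+N$ edges in total. This proves (c).

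It remains to prove (b). Consider lateness with respect to $F$ and the true order. No edge $x\in Q$ is late, since its ends are joined in $F$ by edges that are at most $x$. Because $Q$ is a net, at most $|A|/8$ edges are late.

Let $x=uv\in A$ be an edge that is not late. If the path of $F$ from $u$ to $v$ avoids $Z$, then $x$ is its own image and is valid. Otherwise, $x$ has the image $\pi(u)\pi(v)$. Suppose that $x$ is not valid, and say that the path from $u$ to $\pi(u)$ is at fault. Let $\beta(u)$ be the heaviest edge of this path, so that $x\leq\beta(u)$. The path from $u$ to $v$ meets $Z$, and its edges are at most $g(u,x)$. By the minimax property in line~\ref{line:anchor},
$$x\leq\beta(u)\leq g(u,x).$$
The groups at $u$ are consecutive in weight, so this can hold only for edges $x$ in one single group at $u$. Hence the number of edges that are neither late nor valid is at most $\sum_u\lceil d(u)/16\rceil\leq|A|/8+N$.

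Altogether, at least $3|A|/4-N$ edges are settled. We may take $\gamma_0:=3/4$.

\section{Many Reductions for the Price of One}
\label{sec:iterate}

We now assume Proposition~\ref{prop:main} for $k$ and prove it for $k+1$. We refer to the procedure for $k$ as the {\sl inner} procedure. Put
$$
\gamma:=\gamma_k,\qquad \varepsilon:=\gamma/100,\qquad J:=\lceil i/\varepsilon\rceil,\qquad h_r:=\Phi_k^{\,r}(h)\quad(0\leq r\leq i).
$$
Thus $h_0=h$ and $h_r=\Phi_k(h_{r-1})$, and the components of $H$ have at most $s_{h_i(i)}$ nodes.

\subsection{Stacks of Versions}

The procedure runs in $J$ rounds. It builds forests $T_1,\ldots,T_J$ of $H$, starting from $T_0:=\varnothing$.

It also maintains a growing set of {\sl auxiliary nodes}. Each has a label in $H$, a level, and a {\sl rank} in $\{0,\ldots,i\}$. Initially the auxiliary nodes are the nodes of $H$, labeled by themselves, with level $i$ and rank $i$.

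Every edge $x=uv$ of $H$, whether or not it belongs to $A$, has a stack of {\sl versions}. A version consists of an image $u'v'$ and a {\sl guard}. The nodes $u'$ and $v'$ are auxiliary nodes of equal level and equal rank, and we call this the rank of the version. The initial version has image $uv$ and an empty guard. The guard of a version pushed in round $j$ is the union of two paths of $T_j$: from $u$ to the label of $u'$, and from $v$ to the label of $v'$.

The version at the top of a stack is called {\sl current}. The current versions form a routing of $H$. Let $H_{r,\ell}$ be the part of its image graph on the auxiliary nodes of rank $r$ and level $\ell$.

Given a forest $T$ of $H$ and a linear order on $E$, we say that $x$ is {\sl exposed} if all of the following hold:
\begin{itemize}
\item the current guard of $x$ is nonempty;
\item $T$ contains a path between the ends of $x$;
\item the maximum of the union of this path and the guard belongs to the guard.
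\end{itemize}
Let $\mathcal E_j$ be the family of the sets of exposed edges at the start of round $j$, over all $T$ and all linear orders. For a given $T$, all the paths and guards lie in $T\cup T_1\cup\cdots\cup T_{j-1}$, which has at most $JN$ edges. By Lemma~\ref{lem:count} and~\eqref{eq:binom},
\begin{equation}
\label{eq:E}
\log|\mathcal E_j|\quad\text{is small.}
\end{equation}
Let $X_j\in\mathcal E_j$ be the set of edges exposed with respect to $T_j$ and the true order. Determining $X_j$ in every round would cost too many comparisons. We use an approximation $\Pop_j$ instead.

\subsection{The Procedure}

The procedure is Algorithm~\ref{alg:iterate}. The partition in its first line is specified in Section~\ref{sec:histories}.

\begin{algorithm}[h!]
\caption{The procedure for $k+1$}\label{alg:iterate}
\begin{algorithmic}[1]
\STATE \label{line:partition} partition $A$ into $A_1,\ldots,A_J$
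\FOR{$j=1,\ldots,J$}
\STATE \label{line:test} test each $x\in A_j$: it {\sl passes} if it is heavier than every edge of its current guard, and {\sl fails} otherwise
\STATE \label{line:inner} for each nonempty $H_{r,\ell}$ with $r\geq1$, run the inner procedure on $H_{r,\ell}$, with the function $h_{r-1}$, the level $\ell$, and the set of those edges of $A_j$ that passed and lie in $H_{r,\ell}$
\STATE \label{line:net} let $Q_j$ be an $\varepsilon$-net of the set of failed edges of $A_j$, for the complements of the members of $\mathcal E_j$
\STATE \label{line:forest} let $T_j$ be the minimum spanning forest, in $H$, of the union of $T_{j-1}$, $Q_j$, and the forests returned in line~\ref{line:inner}
\STATE \label{line:net2} let $Q'_j$ be an $(\varepsilon/J)$-net of $A$, for the symmetric differences of two members of $\mathcal E_j$
\STATE \label{line:occam} determine $X_j\cap Q'_j$, and choose $\Pop_j\in\mathcal E_j$ with $\Pop_j\cap Q'_j=X_j\cap Q'_j$
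\STATE \label{line:pop} for each edge in $\Pop_j$, pop its current version
\STATE \label{line:push} for each other edge of $H$ that received an image in line~\ref{line:inner}, push a version with this image, provided that the two paths forming its guard exist in $T_j$
\ENDFOR
\RETURN $T_J$, and the routing formed by the auxiliary nodes and the current versions of rank $0$
\end{algorithmic}
\end{algorithm}

The new nodes of a routing returned for $H_{r,\ell}$ become auxiliary nodes of rank $r-1$. They keep their levels. Such a node is labeled by a node of $H_{r,\ell}$, and we give it the label of that node in $H$.

An edge with an empty guard belongs to no member of $\mathcal E_j$, so initial versions are never popped. Ranks decrease by one along each stack, so a stack has at most $i$ versions above the initial one.

We check that the inner calls are legitimate. The graph $H_{r,\ell}$ is a subgraph of a disjoint union of image graphs returned by earlier calls, or of $H$ itself if $r=i$. By (a), its components have at most $s_{h_r(\ell)}$ nodes, as the inner procedure requires, and none is larger than the largest component of $H$.

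Next, let $b_j(\ell):=(1+\ell^2t_k(\ell))^j$. We claim that after $j$ rounds there are at most $b_j(\ell)\lambda m/s_\ell$ auxiliary nodes of level $\ell$. This is clear for $j=0$. In round $j$, we run the inner procedure on $H_{r,\ell}$ with the parameter $\lambda\,b_{j-1}(\ell)$ in place of $\lambda$. Nodes of level $\ell'$ are created only by calls with $\ell\leq\ell'$, and there are at most $i\ell'\leq(\ell')^2$ such calls. Each of them creates at most $t_k(\ell')\,b_{j-1}(\ell')\lambda m/s_{\ell'}$ nodes of level $\ell'$. The claim follows.

All levels satisfy $\ell\geq i$, so $J\leq\lceil\ell/\varepsilon\rceil$, and $b_J(\ell)$ is bounded by a tame function of $\ell$. This proves property (a) for the output.

For an inner call at level $\ell$, the term ``$t_k(i)N$'' of Proposition~\ref{prop:main} is at most $t_k(\ell)\,b_J(\ell)\lambda m/s_\ell$. We call this the {\sl overhead} of the call. There are at most $iJ$ calls per level. By~\eqref{eq:sum},
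\begin{equation}
\label{eq:overhead}
\text{the total overhead of all inner calls is small.}
\end{equation}

We can now prove (c). In line~\ref{line:test}, every guard consists of two paths in one of $T_1,\ldots,T_{j-1}$. By Theorem~\ref{th:komlos}, this line takes $O(|A_j|+JN)$ comparisons. In the same way, line~\ref{line:occam} takes $O(|Q'_j|+JN)$ comparisons. Both nets are small, by~\eqref{eq:E}. A forest returned by an inner call has fewer edges than the graph of that call has nodes, so the subroutine calls in line~\ref{line:forest} have small total size. Finally, each edge of $A$ belongs to the input set of at most one inner call. With~\eqref{eq:overhead}, this gives (c), with $c_{k+1}=c_k+O(1)$.

\subsection{Choosing the Partition}
\label{sec:histories}

A {\sl history} specifies, for each round $j$ in turn:
\begin{itemize}
\item for each nonempty $H_{r,\ell}$ with $r\geq1$, a routing in the set that Proposition~\ref{prop:main} attaches to this inner call;
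\item a forest $T_j$ of $H$;
\item a set $\Pop_j\in\mathcal E_j$.
\end{itemize}
Through lines~\ref{line:pop} and~\ref{line:push}, these choices determine the stacks, hence the graphs $H_{r,\ell}$ and the family $\mathcal E_{j+1}$ of the next round. We allow all such sequences of choices, whether or not they occur in an execution. The structural bounds established above hold for all of them.

The set of histories is defined without reference to $A$, to its partition, or to the weights. By \eqref{eq:binom}, \eqref{eq:E} and~\eqref{eq:overhead}, the logarithm of the number of histories is small. A history determines the output routing. We let $\mathcal R$ be the set of routings so obtained, and $\log|\mathcal R|$ is small as required.

Given a history, let $\Stay_j$ be the set of edges that receive a new version in round $j$ which is never popped afterwards. Fix an edge $x$. In each round, its stack undergoes at most one operation, and there are no more pops than pushes. Moreover, its final stack has at most $i$ versions above the initial one. Therefore
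\begin{equation}
\label{eq:stack}
|\{j:x\in\Pop_j\}|\leq J/2\qquad\text{and}\qquad|\{j:x\in\Stay_j\}|\leq i\leq\varepsilon J.
\end{equation}

In line~\ref{line:partition}, we use the partition given by Lemma~\ref{lem:sample}(ii) for the family of all sets $\Pop_j$ and $\Stay_j$, over all $j$ and all histories. For this family, $\tau$ is small. The execution of the algorithm follows some history. Summing the bound of the lemma over $j$ and using~\eqref{eq:stack}, we obtain for that history
\begin{equation}
\label{eq:parts}
\sum_j|\Pop_j\cap A_j|\leq\frac{1+\varepsilon}{2}\,|A|+\sigma,\qquad\qquad\sum_j|\Stay_j\cap A_j|\leq2\varepsilon|A|+\sigma,
\end{equation}
where $\sigma:=2J\tau/\varepsilon$ is small.

\subsection{Counting the Settled Edges}

It remains to prove (b). Note that $T_J\subseteq A$. By the minimax property, two nodes that are joined in some $T_j$ by edges lighter than $x$ are also joined by such edges in all later forests.

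Let $\Err$ be the set of edges of $A$ that lie in the symmetric difference of $\Pop_j$ and $X_j$ for some $j$. This symmetric difference avoids the net $Q'_j$, so it contains at most $\varepsilon|A|/J$ edges of $A$. Hence
\begin{equation}
\label{eq:err}
|\Err|\leq\varepsilon|A|.
\end{equation}

\begin{lemma}
\label{lem:pass}
At least $0.47\,|A|-\sigma$ edges pass their test.
\end{lemma}

\begin{proof}
Let $x\in Q_j$. Since $x$ failed, it is at most as heavy as some edge of its guard. By line~\ref{line:forest}, its ends are joined in $T_j$ by edges that are at most $x$. Thus $x\in X_j$.

So the complement of $X_j$ avoids the net $Q_j$, and at most $\varepsilon|A_j|$ failed edges of $A_j$ lie outside $X_j$. The other failed edges of $A_j$ lie in $\Pop_j$ or in $\Err$. By \eqref{eq:parts} and~\eqref{eq:err}, the total number of failures is at most $(1/2+5\varepsilon/2)|A|+\sigma$. Finally, $\varepsilon\leq1/100$.
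\end{proof}

Call an edge $x\in A_j$ {\sl useful} if it passes its test and, in addition, either its tested version has rank $0$ or it is settled by its inner call in round $j$.

\begin{lemma}
\label{lem:useful}
If $x\in A_j$ is useful and $x\notin\Err\cup\Stay_j$, then $x$ is settled by the output.
\end{lemma}

\begin{proof}
Say that a version of $x$ is {\sl safe} if all edges of its guard are lighter than $x$. The tested version is safe. We first note:
\begin{quote}
$(*)$\quad if a safe version of $x$ is popped in some round, then $x$ is $T_J$-heavy.
\end{quote}
Indeed, if this happens in round $j'$, then $x\in X_{j'}$ because $x\notin\Err$. So the ends of $x$ are joined in $T_{j'}$ by edges that are at most the heaviest edge of the guard, and this edge is lighter than $x$.

Suppose that the tested version has rank $0$. Nothing is ever pushed on top of it. If it is popped, then $(*)$ applies. Otherwise it gives the image of $x$ in the output, and $x$ is valid.

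Now suppose that $x$ is settled by its inner call, and let $F'$ be the forest returned by that call. The edges of $F'\cup\{x\}$ all passed in round $j$. So they are valid for $T_{j-1}$ and the routing formed by the current versions. By Lemma~\ref{lem:lift} and line~\ref{line:forest}, any path of $F'$ made of edges lighter than $x$ yields a path of $T_j$, between the labels of its ends, made of edges lighter than $x$. The same holds between each end of $x$ and the label of the corresponding end of its current image.

If $x$ is $F'$-heavy in the graph of the inner call, it follows that $x$ is $T_j$-heavy, and we are done. Otherwise $x$ is valid for the inner routing. Then $T_j$ joins each end of $x$, by edges lighter than $x$, to the label of the corresponding end of its new image. If $x\in\Pop_j$, then $(*)$ applies to the tested version. If not, line~\ref{line:push} pushes a new version of $x$, and this version is safe. Since $x\notin\Stay_j$, it is popped later, and $(*)$ applies again.
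\end{proof}

By Lemma~\ref{lem:pass}, property (b) of the inner calls, and~\eqref{eq:overhead}, the number of useful edges is at least $0.47\,\gamma|A|$ minus a small quantity. By Lemma~\ref{lem:useful}, \eqref{eq:parts} and~\eqref{eq:err}, the number of settled edges is then at least
$$(0.47\,\gamma-3\varepsilon)\,|A|=0.44\,\gamma\,|A|$$
minus a small quantity. Hence (b) holds with $\gamma_{k+1}:=\gamma_k/4$. Taking for $t_{k+1}$ a tame function that dominates the finitely many tame functions used above completes the proof of Proposition~\ref{prop:main}.

\section{From Routings to Spanning Trees}
\label{sec:final}

In this section $k$ is fixed, $\gamma:=\gamma_k$, and the hidden constants depend on $k$.

\begin{lemma}
\label{lem:discard}
There is a tame function $t$ with the following property. Let $G$ have at most $m$ edges and at most $m/s_i$ non-isolated vertices, and let its components have at most $f_k(i)$ vertices. Then we can discard edges outside the minimum spanning forest of $G$ until at most $(1-\gamma+t(i)/s_i)\,m$ edges remain. This takes $O(m)$ comparisons, and subroutine calls on at most $t(i)m/s_i$ edges in total, with no component larger than the largest component of $G$.
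\end{lemma}

\begin{proof}
Delete the isolated vertices, and apply Proposition~\ref{prop:main} with $H=G$, $h=\suc$, $\lambda=1$, and $A$ the set of all edges. Let $(F,\psi)$ be the output. By Theorem~\ref{th:komlos}, $O(m)$ comparisons identify the $F$-heavy edges and the valid edges. Discard the $F$-heavy ones.

Next, compute the minimum spanning forest of the graph formed by the images of the valid edges, running the algorithm of~\cite{FT87} on each component. A component of level $\ell$ has at most $s_{\ell+1}$ nodes. So the number of comparisons is
$$O\Big(m+\sum_{\ell\geq i}t_k(\ell)\,\frac{m}{s_\ell}\,\log s_{\ell+1}\Big)=O(m).$$
By Lemma~\ref{lem:lift}, a valid edge outside this forest is heavy in $G$, and we discard it.

The number of settled edges that survive is at most the number of nodes of $\psi$, which is small by~\eqref{eq:sum}. The number of unsettled edges is at most $(1-\gamma)m$ plus a small quantity.
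\end{proof}

Choose $i_0$ such that $t(i)/s_i\leq\gamma/4$ for all $i\geq i_0$.

\begin{lemma}
\label{lem:bound}
Let $i\geq i_0$ and $n\leq f_k(i)$. The minimum spanning forest of any graph with $n$ vertices and $m$ edges can be found with $O(m+n\,s_{i+1})$ comparisons.
\end{lemma}

\begin{proof}
Consider all graphs whose components have at most $n$ vertices. Let $\rho$ be the supremum, over these graphs, of the depth of an optimal comparison tree divided by the number of edges. It is finite, by Bor\r{u}vka's algorithm. We implement the subroutine by optimal comparison trees.

We first show that $\rho=O(2^i)$. Take such a graph, with $m$ edges. In a {\sl Bor\r{u}vka phase}, the lightest non-loop edge at each vertex is contracted, and loops are deleted. This costs at most $2m$ comparisons and at least halves the number of non-isolated vertices. After $2^i+1$ phases, at most $m/s_i$ such vertices remain. Now apply Lemma~\ref{lem:discard}, and solve the remaining graph optimally. The total number of comparisons is at most
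$$O(2^im)+\rho\,\frac{\gamma}{4}\,m+\rho\Big(1-\frac{3\gamma}{4}\Big)m.$$
Thus $\rho\leq O(2^i)+(1-\gamma/2)\rho$, which gives $\rho=O(2^i)$.

Now take a graph with $n$ vertices. As long as its current number of edges $m'$ is at least $ns_i$, apply Lemma~\ref{lem:discard} with $m'$ in place of $m$. Including the subroutine calls, this costs $O(m')+\rho\,t(i)m'/s_i=O(m')$ comparisons, because $2^it(i)/s_i$ is bounded. Each application multiplies the number of edges by at most $1-3\gamma/4$, so these steps cost $O(m)$ in total. Finally, solve the remaining graph with at most $\rho\,ns_i=O(n\,s_{i+1})$ comparisons.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $k\geq1$. Apply Lemma~\ref{lem:bound} with $k+1$ in place of $k$, and with $i:=\max\{i_0,4,\varphi_{k+1}(n)\}$. We claim that $s_{i+1}=O(\varphi_k(n))$.

This is clear if $i\leq\max\{i_0,4\}$. Otherwise $f_{k+1}(i-1)<n$, and Lemma~\ref{lem:growth}(i) gives
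$$n>f_{k+1}(i-1)\geq f_k\big(f_k^{(3)}(i-1)\big)\geq f_k\Big(2^{2^{2^{i-1}}}\Big)\geq f_k(s_{i+1}).$$
Hence $s_{i+1}<\varphi_k(n)$, as claimed.

So $O(m+n\,\varphi_k(n))$ comparisons suffice, and Theorem~\ref{th:PR} turns this into a bound on the running time. The last sentence of the theorem is the case $k=3$, by Lemma~\ref{lem:growth}(ii).
\end{proof}

\section*{A Final Remark}

Our proof stops short of a linear bound for a specific reason. Within one application of Algorithm~\ref{alg:iterate}, a single test covers a whole stack of reductions. But an edge is tested once more at each of the $k$ levels of nesting, and the fraction $\gamma_k$ of settled edges decreases with $k$. The tests cannot simply be merged, since an inner procedure changes its guards far more often than the outer one can afford to apply Theorem~\ref{th:komlos}. This resembles online verification of spanning trees, for which Pettie~\cite{P06} proved an inverse Ackermann lower bound. We know of no superlinear lower bound for the problem studied here. By Theorem~\ref{th:main}, any such bound would have to exceed $m$ by a factor that is $O(\varphi_k(n))$ for every $k$.

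\appendix

\section{Growth of the Functions $f_k$}
\label{app:growth}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Inequalities between functions are pointwise. We show by induction on $k$ that $\Phi_k$ maps $\mathcal M$ to $\mathcal M$, preserves inequalities, and satisfies $\Phi_k(h)\geq\Phi_0(h)\geq h$. This is clear for $k=0$. If it holds for $k$, then the functions $\Phi_k^{\,r}(h)$ belong to $\mathcal M$ and increase with $r$. Hence $i\mapsto(\Phi_k^{\,i}(h))(i)$ is nondecreasing, is at least $\Phi_k(h)$, and depends monotonically on $h$. The induction also shows that $\Phi_{k+1}(h)\geq\Phi_k(h)$.

(i) We have $\Phi_0^{\,r}(h)=h^{(2^r)}$. Thus $f_1(i)=i+2^i$, and $f_k\geq f_1$ for $k\geq1$. Moreover,
$$f_{k+1}(i)=\big(\Phi_k^{\,i-1}(f_k)\big)(i)\geq\big(\Phi_0^{\,i-1}(f_k)\big)(i)=f_k^{(2^{i-1})}(i).$$

(ii) Since $\Phi_1(h)(i)=h^{(2^i)}(i)\geq h^{(i)}(i)$, induction on $r$ gives $\Phi_1^{\,r}(\suc)\geq A_r$. Hence $f_2(i)\geq A_i(i)$, and so $\varphi_2\leq\alpha$.

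Finally, $f_k(\varphi_k(x))\geq x$ for all $x$, so $f_k^{(j)}(\varphi_k^{(j)}(n))\geq n$. Let $i:=\max\{j,\varphi_k^{(j)}(n)\}$. Then $2^{i-1}\geq j$, and (i) yields $f_{k+1}(i)\geq f_k^{(j)}(i)\geq n$. Therefore $\varphi_{k+1}(n)\leq i$.
\end{proof}

\end{document}
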